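# One-sided estimates for surfaces of bounded mean curvature in three-manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We extend the Meeks–Tinaglia one-sided curvature estimate for $H$-disks in $\mathbb R^3$ to $H$-surfaces of bounded genus and zero flux in every simply-connected homogeneous three-manifold except $\mathbb S^2\times\mathbb R$, where it fails even for disks. The constants do not depend on $H$. We also prove a one-sided estimate, in an arbitrary Riemannian metric, for embedded disks whose mean curvature is only bounded and may change sign. Both results follow from a limit lamination theorem proved by induction on scales.

## 1. Introduction.

This paper concerns embedded surfaces that come close to a plane without meeting it. Colding and Minicozzi [4] bounded the curvature of a minimal disk in $\mathbb R^3$ in this position. Meeks and Tinaglia [16, Theorem 1.1] did the same for disks of constant mean curvature, with a bound independent of the mean curvature. We enlarge the class of ambient spaces, allow topology, and drop the constancy of the mean curvature.

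An *$H$-surface* is a connected, oriented, embedded surface with constant mean curvature $H\ge0$, where $H$ is the average of the principal curvatures. We write $\mathbb B(x,R)$ for an open Euclidean ball, $\mathbb B(R)=\mathbb B(0,R)$, and $g_0$ for the Euclidean metric. Flux is defined in Section 2; every $H$-disk in the spaces of Theorem 1.1 has zero flux.

**Theorem 1.1 (One-sided curvature estimate for $H$-surfaces).** *Let $X$ be a simply-connected homogeneous three-manifold other than $\mathbb S^2(\kappa)\times\mathbb R$, and let $k\ge0$. There are $\varepsilon,C,R_X>0$, with $R_X=\infty$ when $X=\mathbb R^3$, such that the following holds in normal coordinates at any point, for $0<R<R_X$. Let $M\subset X$ be a compact $H$-surface with non-empty boundary, genus at most $k$ and zero flux. If*
$$M\cap\mathbb B(R)\cap\{x_3=0\}=\emptyset\quad\text{and}\quad\partial M\cap\mathbb B(R)\cap\{x_3>0\}=\emptyset,\tag{1}$$
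*then $|A_M|\le C/R$ on $M\cap\mathbb B(\varepsilon R)\cap\{x_3>0\}$.*

The theorem of [16] is the case where $X=\mathbb R^3$ and $M$ is a disk. Small catenoids show that the flux hypothesis is needed.

The space $\mathbb S^2\times\mathbb R$ is a true exception. As $H\to0$, its rotational $H$-spheres [18] collapse to a double copy of a slice, and their curvature blows up at a neck. Removing a small disk far from the neck gives $H$-disks that lie above a nearby slice and violate the estimate. Thus Theorem 1.1 determines exactly which simply-connected homogeneous three-manifolds admit the estimate.

These disks are not contained in a small ball. For disks that are, neither the metric nor the mean curvature needs any special form.

**Theorem 1.2 (One-sided estimate for bounded mean curvature).** *There are absolute constants $c_*,\varepsilon>0$ with the following property. Let $g$ be a smooth metric on $\overline{\mathbb B}(R)$ with $g(0)=g_0$ and $R|\partial g|\le c_*$. Let $M\subset\overline{\mathbb B}(R)$ be a smooth compact embedded disk that satisfies (1) and whose mean curvature function in $g$ satisfies $|H|\le\frac1{2R}$. Then each $p\in M\cap\mathbb B(\varepsilon R)\cap\{x_3>0\}$ has a neighborhood in $M$ that is a graph, with gradient at most $1$, over the disk of radius $\varepsilon R$ about $p$ in $T_pM$.*

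Every sufficiently small ball in a Riemannian three-manifold has such coordinates. Elliptic estimates then give uniform $C^{1,\alpha}$ bounds. They give $|A_M|\le C/R$ if $H$ and $\partial g$ also satisfy scale-invariant Hölder bounds.

A curvature estimate for $H$-disks in homogeneous manifolds was announced by Meeks and Tinaglia [12, Theorem 11.13]; we know of no published proof. Jiang [8] discusses versions for disks in hyperbolic space. In $\mathbb R^3$, the passage from disks to bounded genus is close to results in [15, 17]. The main new points here are the general ambient space and the non-constant mean curvature.

The proof in [16] relies on extending a small multi-valued graph to a definite scale. This is done in [15] with stable minimal disks on the mean convex side. In Theorem 1.2 there is no mean convex side, and sheets may converge to an unstable surface with any multiplicity. We argue instead at the first scale where the helicoidal picture fails. The picture at smaller scales identifies the blow-up limit, and the limit restores the picture at the failing scale. The Colding–Minicozzi theory enters only through classification theorems for complete minimal surfaces in $\mathbb R^3$.

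Several ideas come from earlier work:

- Following a chain of helicoids is from [16].
- The sublinear growth of the separation between sheets, and its use to control the gradient, are from [3].
- Claim 3.9 is a variant of the properness argument of [5], with a separation argument from [13].
- The non-zero flux between two columns appears in [17], and the orthogonality of the singular curve to the leaves is due to Meeks [9].
- Our treatment of large $H$ follows the plan of [15].

## 2. Preliminaries.

Write $x=(x',x_3)$, and let $\nu$ denote a Euclidean unit normal. Each space $X$ in Theorem 1.1 is a Lie group with a left-invariant metric [10], and $H_1(X)=H_2(X)=0$.

**Definition 2.1.** Let $\gamma$ be a 1-cycle in an $H$-surface $M\subset X$, with conormal $n$, and let $\Gamma$ be a 2-chain in $X$ with boundary $\gamma$ and normal $N$. The *flux* of $\gamma$ along a right-invariant Killing field $Y$ is
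$$\int_\gamma\langle n,Y\rangle-2H\int_\Gamma\langle N,Y\rangle .$$
It is independent of $\Gamma$, and orientations are chosen so that it vanishes when $\gamma$ bounds in $M$. The surface has *zero flux* if all these numbers vanish.

**Definition 2.2.** A smooth surface $M$, possibly disconnected, is *$(k,\delta)$-admissible* in $B=\mathbb B(x,R)$ if it is properly embedded in $B$, has genus at most $k$, and satisfies:

(a) $R|H|\le\delta$ in some smooth metric $g$ on $B$ with $|g-g_0|+R|\partial g|\le\delta$;

(b) $\left|\int_\gamma\nu\times dx\right|\le\delta\,\mathrm{Length}(\gamma)$ for every piecewise smooth closed curve $\gamma\subset M$.

An *admissible sequence* consists of surfaces $M_n$ that are $(k,\delta_n)$-admissible in $\mathbb B(R_n)$, with $k$ fixed, $\delta_n\to0$ and $R_n\to\infty$.

Admissibility is preserved by similarities and by restriction to smaller balls.

Let $r_M(x)$ be the supremum of those $t$ for which $\mathbb B(x,t)\subset B$ and each $p\in M\cap\mathbb B(x,t)$ has a neighborhood in $M$ that is a graph, with gradient at most $1$, over the disk of radius $t$ about $p$ in $T_pM$. This function is positive and 1-Lipschitz.

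For an admissible sequence we always pass to a subsequence so that $r_{M_n}\to r_\infty$ locally uniformly, allowing $r_\infty\equiv\infty$. Put $S=\{r_\infty=0\}$. By interior $C^{1,\alpha}$ estimates and the maximum principle, a further subsequence converges to a minimal lamination $\mathcal L$ of $\mathbb R^3-S$. The convergence of sheets is $C^1$, with unrestricted multiplicity.

**Theorem 2.3 (Limit lamination theorem).** *For an admissible sequence, one of the following holds.*

1. *$S=\emptyset$ and $\mathcal L$ is a possibly empty union of parallel planes.*
2. *$S=\emptyset$ and $\mathcal L$ is a helicoid.*
3. *$S$ is a line and $\mathcal L$ is the foliation by planes orthogonal to $S$, restricted to $\mathbb R^3-S$.*

We will use these known results.

**(F1)** A non-flat leaf of a minimal lamination of $\mathbb R^3$ with bounded curvature is properly embedded [13, Theorem 1.6].

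**(F2)** Two disjoint properly embedded minimal surfaces in $\mathbb R^3$ are parallel planes [7].

**(F3)** The two-sided cover of a limit leaf of a minimal lamination is stable [11]. A complete two-sided stable minimal surface in $\mathbb R^3$ is a plane [6].

**(F4)** A connected properly embedded minimal surface in $\mathbb R^3$ with more than one end has non-zero flux [2].

**(F5)** A non-flat properly embedded minimal surface in $\mathbb R^3$ with finite genus and one end is conformally a once-punctured compact surface. After a rotation, $dx_3+i\,dx_3^*$ has a double pole at the puncture [1]. If the genus is zero, the surface is a helicoid [13].

**(F6)** Let $\Sigma\subset\mathbb R^3$ be complete, connected and non-compact, with constant mean curvature $H>0$, finite genus and bounded curvature. Suppose it has an embedded collar of fixed width on its mean convex side. Then an embedded Delaunay surface is a component of a limit of translates of $\Sigma$ [14, Minimal Element Theorem].

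**Lemma 2.4.** *Suppose $S=\emptyset$ and $\mathcal L$ consists of one non-flat properly embedded surface $L$. Then $L$ is a helicoid. Near each compact domain of $L$, the surface $M_n$ is eventually a union of normal graphs converging to that domain in $C^1$.*

*Proof.* In a thin tubular neighborhood of a compact connected domain of $L$, the surface $M_n$ is a finite cover of the domain. Its sheets are ordered by signed distance, so the cover is trivial. Hence $L$ has genus at most $k$ and, by (b), zero flux.

By (F4), $L$ has one end. By (F5) and zero flux, $x_3+ix_3^*$ is a meromorphic function with one simple pole. So the genus is zero and $L$ is a helicoid. ∎

Next let $u(\rho,\theta)$ be a function on part of the universal cover of the punctured plane. Put $w=u(\rho,\theta+2\pi)-u(\rho,\theta)$ and $\rho_j=2^j\rho_0$. With $A_j=\{\rho_j/2\le\rho\le2\rho_j,\ |\theta|\le2\pi\}$, define
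$$m_j=\rho_j^{-1}\sup_{A_j}|w|,\qquad E_j=\rho_j^{-1}\inf_{\ell\text{ affine}}\ \sup_{A_j}|u-\ell| .$$

**Lemma 2.5.** *There are absolute constants $J\in\mathbb N$ and $\sigma,C>0$ with the following property. Let $u$ be defined for $2^{-J-1}\rho_j\le\rho\le2^{J+1}\rho_j\le1$ and $|\theta|\le J$. Suppose $|\nabla u|\le\sigma$, $w$ has no zeros, and $|g-g_0|+|\partial g|+|H|\le\delta\le\sigma$, where $H$ is the mean curvature of the graph in $g$. Then*
$$m_{j+1}\le\tfrac34m_j+C\delta\rho_j,\tag{2}$$
$$E_j\le\frac1{4J+2}\max_{|i-j|\le J}E_i+C\max_{|i-j|\le J}m_i+C\delta\rho_j.\tag{3}$$
*If $H$ is constant and $|\partial^2g|\le\delta$, then (2) holds without its last term.*

*Proof.* Fix $J$ large. We argue by contradiction along a sequence with $\sigma\to0$ and $C\to\infty$, dilating the domain so that $\rho_j=1$.

Before dilation, subtracting the mean curvature equations of two sheets gives
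$$\operatorname{div}(a\nabla w+b)=f,\qquad a=I+O(\sigma),\quad b=O(\delta|w|),\quad f=O(\delta).$$
Suppose (2) fails, and normalize $|w|$ by its supremum on $A_{j+1}$. The inhomogeneous terms tend to zero. Moser's Harnack and Hölder estimates give a positive harmonic limit $h$ with $\sup_{A_{j+1}}h\ge\frac32\sup_{A_j}h$. But $h$ is defined on a square of side comparable to $J$ in the coordinates $(\log\rho,\theta)$. For large $J$ this contradicts Harnack's inequality. Under the additional hypotheses, $f=O(\delta(|w|+|\nabla w|))$, so the same argument needs no error term.

Suppose (3) fails. Subtract from $u$ its best affine approximation on $A_j$, and divide by $\rho_j\max_iE_i$. Comparing approximations on overlapping annuli shows that the resulting functions are bounded. They solve non-divergence equations whose coefficients tend to $I$ and whose right sides tend to zero. Their separations also tend to zero. They therefore converge to a single-valued harmonic function $v$ on an annulus.

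On the innermost and outermost annuli, $v$ is within $2^{-J}$ and $2^J$, respectively, of affine functions. Expand $v$ in a Fourier series. The inner bound controls the logarithmic term and the negative powers, and the outer bound controls the powers of degree at least two. It follows that on $A_j$ the function $v$ is within $C'2^{-J}$ of an affine function, with $C'$ absolute. This is a contradiction once $C'2^{-J}<1/(4J+2)$. ∎

## 3. The proof of Theorem 2.3.

Put $c=2^{-2J-10}$. We choose a small absolute constant $\tau$, then any sufficiently large $K$, and then a small $\eta=\eta(K)\le K^{-3}$. The letter $C$ and the symbol $O(\cdot)$ involve only absolute constants, independent of $\tau$, $K$ and $\eta$. Let $\mathcal H$ be the helicoid $\{x_1\sin x_3=x_2\cos x_3\}$.

**Definition 3.1.** A triple $(x,s,e)$ is a *core* of $M$, with center $x$, size $s$ and unit direction $e$, if some similarity of ratio $1/s$, sending $x$ to $0$ and the direction $e$ to $e_3$, takes $M$ to a surface $M'$ with the following property. The set $M'\cap\mathbb B(1/\eta)$ is covered by one or more disjoint normal graphs in $M'$ over $\mathcal H\cap\mathbb B(2/\eta)$, each of $C^1$ norm at most $\eta$. These graphs are the *layers* of the core.

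The core *advances* if there is a core $(\hat x,\hat s,\hat e)$ with
$$|\hat x-x-se|+|\hat s-s|\le s/K^2,\qquad|\hat e-e|\le1/K^2 .$$
It *spreads to scale* $R\ge Ks$ if there is a unit vector $e_R$ such that $|\nu\times e_R|\le\tau$ at all points of $M\cap\mathbb B(x,R)$ at distance at least $\tau R$ from the line $x+\mathbb Re_R$.

We call $M$ *controlled* in a set if each core of size at most $1$ centered there advances and spreads to every scale in $[Ks,1]$.

If $(x,s,e)$ is a core, then so is $(x,s,-e)$, and $r_M(x)$ is comparable to $s$. By compactness, we can take $\eta$ so small that no minimal layer is stable, and that any helicoid containing a layer of $(0,1,e_3)$ is the image of $\mathcal H$ under a similarity within $K^{-2}/10$ of the identity.

**Lemma 3.2.** *There is $K_1=K_1(k,K)$ such that if $M$ is $(k,1/K_1)$-admissible in $\mathbb B(x,K_1)$ and $r_M(x)\le1$, then $M$ has a core $(y,s,e)$ with $|y-x|+s\le K_1r_M(x)$.*

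*Proof.* Take a counterexample for each $K_1=n$, normalized so that $x=0$ and $r_M(0)=1$. Let $z_n$ maximize $(\sqrt n-|z|)/r_M(z)$ on $\overline{\mathbb B}(\sqrt n)$, and dilate about $z_n$ by $1/r_M(z_n)\ge1$.

We obtain an admissible sequence with $r_\infty\ge\frac12$ and $r_\infty(0)=1$. Its limit has bounded curvature and a non-flat leaf. By (F1), (F2) and Lemma 2.4, the limit is a helicoid. Points on its axis are centers of cores for large $n$, a contradiction. ∎

In the next two lemmas we assume $|g-g_0|+|\partial g|+|H|\le\delta\le\tau$ in $\mathbb B(2)$.

**Lemma 3.3.** *Let $(0,s,e_3)$ be a core with $Ks\le c$ that spreads to every scale in $[Ks,1]$. Let $q\in M$ satisfy $|q'|=Ks$ and $|q_3|\le Ks/4$, and measure $\theta$ from $q$. Then $M$ contains a graph $u$ through $q$ over $\{Ks\le\rho\le\frac14,\ |\theta|\le J\}$, which we call a wing. Moreover:*

1. *$|\nabla u|=O(\tau)$. In fact $|\nu\times e_3|=O(\tau)$ at all points of $M\cap\mathbb B(\frac12)$ with $|x'|\ge\max(|x_3|,Ks/2)$.*
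2. *$|w|\le C\rho\big((Ks/\rho)^{1/3}+\delta\big)$ for $2Ks\le\rho\le c$ and $|\theta|\le2\pi$.*
3. *$|\nabla u(\frac14,0)|\le C(K^{-1}+\delta+\omega)$, where $\omega$ is the oscillation of $\nabla u$ over $\{\rho\ge c\}$.*

*Proof.* For $\rho\le2^{2J+4}Ks$, the layer through $q$ supplies $u$, with $|\nabla u|\le C/K$ and $w\ne0$. Let $\rho^*\le\frac14$ be the largest radius to which $u$ extends with $|\nabla u|\le\sigma$. On this range $|u|\le\rho/2$, and $w\neq0$ because $M$ is embedded.

For $\rho\le\rho^*$, use spreading at scale $R=4\rho$. The graph over the circle of radius $\rho$ cannot lie within $\tau R$ of a line. So $e_R$ makes an angle $O(\sigma+\tau)$ with the vertical line. Consequently the graph continues over $[\rho/2,2\rho]$ without coming within $\tau R$ of $\mathbb Re_R$, and $\nabla u$ oscillates by $O(\tau)$ there.

Take $\rho_0=Ks$. Let $\omega^*=O(\tau)$ be the oscillation of $\nabla u$ over the last $2J+4$ dyadic annuli below $\rho^*$. On those annuli $E_j+m_j\le C\omega^*$, and on the first $2J+2$ annuli $E_j+m_j\le C/K$. Summing (2), and then (3), over the remaining indices gives
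$$\sum_j(m_j+E_j)\le C(K^{-1}+\delta+\omega^*).$$
By interior gradient estimates, $\nabla u$ changes by at most $C(E_{j-1}+E_j+E_{j+1}+\delta\rho_j)$ along $\theta=0$ between $\rho_j$ and $\rho_{j+1}$. Hence
$$|\nabla u(\rho,0)|\le C(K^{-1}+\delta+\omega^*).$$
Together with the oscillation bound, this gives $|\nabla u|=O(\tau)$ on the whole graph. For small $\tau$ this is less than $\sigma$, so $\rho^*=\frac14$, and item 3 follows.

We also get $|e_R\times e_3|=O(\tau)$ for $4Ks\le R\le1$. Together with the layers near the center, this gives the rest of item 1. Iterating (2) gives item 2. ∎

**Lemma 3.4.** *Let $M$ be controlled in $\mathbb B(1)$, and let $(0,s,e)$ be a core with $Ks\le c/2$ and $e=e_3+O(\tau)$. Advancing repeatedly in both directions produces a chain of cores $(x_j,s_j,e_j)$, with $x_0=0$ and $e_j=e_3+O(\tau)$, whose heights increase with $j$ and span $[-\frac1{25},\frac1{25}]$.*

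*Let $(a(z),z)$ and $s(z)$ interpolate the centers and sizes linearly. Then $|a'|=O(\tau)$ and $|s'|\le2/K^2$. Put*
$$t(x)=|x'-a(x_3)|,\qquad T=\{t<Ks(x_3)\}.$$
*For $p\in M\cap\mathbb B(c)$:*

1. *If $p\notin T$, then $|\nu(p)\times e_3|=O(\tau)$.*
2. *For some $j$ with $|x_j|\le C(|p|+Ks)$, the point $p$ lies either on a layer of the $j$-th core within $3Ks_j$ of $x_j$, or on a wing of that core with $|\theta|\le\pi$.*
3. *There is a path in $M$ of length at most $C(|p|+Ks)$ from $p$ to $\mathbb B(Ks)$.*

*Proof.* Suppose $x_j\in\mathbb B(\frac1{20})$ and $Ks_j\le c$. The curve $\rho=\frac15$ on a wing of the original core contains a point where Lemma 3.3(1) applies to both cores. Thus $|e_j\times e|=O(\tau)$, and the sign of $e_j$ is preserved from step to step.

Each step therefore changes the height by about $s_j$, the horizontal position by $O(\tau s_j)$, and the size by at most $s_j/K^2$. In particular $Ks_j\le c$ persists. Since $r_M$ has a positive lower bound on $\mathbb B(\frac1{20})$, the chain leaves this ball in finitely many steps. Item 1 follows by applying Lemma 3.3(1) to the core nearest to $p$ in height.

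Item 2 is clear if $t(p)\le2Ks(p_3)$. Otherwise write $p'=a(p_3)+t(p)v$, and intersect $M$ with the ruled surface $\{(a(z)+tv,z):t>0\}$. By Lemma 3.3(1), applied as in item 1, the intersection outside $T$ is a curve along which $|dz|\le C\tau|dt|$.

Follow this curve from $p$ with $t$ decreasing until $t=2Ks(z)$. Let $x_j$ be the center nearest in height to the endpoint. Seen from $x_j$, the curve stays within an angle $O(\tau)$ of the direction $v$. So it lies on a wing of that core, which proves item 2.

This curve has length at most $C|p|$. Continue within a layer to a point near $x_j$, and then along the chain to the origin, using the overlap of consecutive cores. This proves item 3. ∎

The main step is to identify limits under the assumption of control.

**Proposition 3.5.** *Suppose an admissible sequence is controlled in each compact set for all large $n$. Then either item 1 or item 2 of Theorem 2.3 holds, or, after a rotation, $S$ is the graph of a $(C/K)$-Lipschitz map defined on the $x_3$-axis and $\mathcal L$ is the horizontal foliation of $\mathbb R^3-S$.*

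*Proof.* Cores with centers tending to $y$ and sizes tending to zero will be said to *shrink to $y$*. By Lemma 3.2, such cores exist exactly when $y\in S$. If instead the sizes have a positive limit, the layers subconverge to an unstable piece of a leaf, which we call a *limit layer*.

**Claim 3.6.** *Each $y\in S$ lies on a smooth minimal disk $D_y$, properly embedded in $\mathbb B(y,c/2)$, such that $D_y-\{y\}$ lies in a limit leaf. In $\mathbb B(y,c/2)-\{y\}$, the wings of any cores shrinking to $y$ converge to $D_y$ on $|\theta|\le2\pi$.*

*Proof.* By Lemma 3.3, such wings subconverge in $\mathbb R^3-S$ to a single-valued minimal graph over a punctured disk. This graph tends to $y$ at the puncture, and so extends smoothly across it.

Two disks obtained in this way lie in $\mathcal L$ away from $y$. Thus they either agree or meet only at $y$, and the maximum principle excludes the second possibility. This defines $D_y$.

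Take $y=0$, apply Lemma 3.4, and consider the cores of the chain at a small height $z>0$. Their wings subconverge to graphs $G_z$ in $\mathcal L$. At horizontal distance $z$ from the chain, $G_z$ has height at least $z/2$, while $D_y$ has height $O(\tau z)$. Hence $G_z$ is disjoint from $D_y$.

The sizes of these cores have limit at most $2z/K^2$. A diagonal argument and the uniqueness just proved show that $G_z\to D_y$ as $z\to0$. So $D_y-\{y\}$ lies in a limit leaf. ∎

**Claim 3.7.** *Every limit leaf is a plane with a discrete subset of $S$ removed.*

*Proof.* Let $\Lambda$ be a limit leaf, and form $\widehat\Lambda$ by adding each $y\in S$ for which $D_y-\{y\}\subset\Lambda$. Points have zero capacity, so (F3) shows that the two-sided cover of $\widehat\Lambda$ is stable. It suffices to prove completeness.

Fix $c_1>0$ with $KK_1c_1$ much smaller than $c$, and let $p\in\Lambda$. If $r_\infty(p)\ge c_1$, then $\Lambda$ contains a disk of definite radius about $p$.

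Otherwise take $p_n\in M_n$ tending to $p$. By Lemmas 3.2 and 3.4(2), $p_n$ lies on a wing, or near the center of a layer, of a core centered within $c/4$ of $p$. If the sizes had a positive limit, $\Lambda$ would contain a limit layer, contrary to stability. So the cores shrink to some $y\neq p$, and $p\in D_y$. Then $\widehat\Lambda$ contains a disk of radius $c/4$ about $p$. This proves completeness. ∎

Thus each $y\in S$ lies on a plane $\Pi_y$ such that $\Pi_y-S$ is a leaf. All the planes given by Claim 3.7 are parallel, and we take them to be horizontal.

**Claim 3.8.** *A horizontal plane contains at most one point of $S$.*

*Proof.* Otherwise there are $y\ne\hat y$ in $S\cap\Pi_y$ with no point of $S$ between them. Fix cores shrinking to each. Let $I$ be the segment $[y,\hat y]$ with a small length $\epsilon$ removed at both ends.

Consider arcs in $M_n$ that project vertically onto $I$. Call one *outgoing* if it starts on a wing of the core at $y$, with $|\theta|\le\pi$, and has $\nu_3>0$. Call one *returning* if it starts in the same way on a wing of the core at $\hat y$ and has $\nu_3<0$.

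For each large $n$ there are finitely many such arcs. By Claim 3.6 they converge uniformly to $I$, together with their tangent planes. Each layer has wings with both signs of $\nu_3$ in every horizontal direction. So by Lemma 3.4(3), the end of any arc can be joined in $M_n$ to the start of an arc of the other kind by a path of length at most $C\epsilon$.

By finiteness, repeating this construction produces a closed curve $\gamma$ with $N\ge1$ arcs of each kind. Both the normal and the direction of travel reverse between the two kinds, so their contributions add:
$$\int_\gamma\nu\times dx=2N\big(e_3\times(\hat y-y)+O(\epsilon)+o(1)\big).$$
Also $\mathrm{Length}(\gamma)\le2N(|\hat y-y|+C\epsilon+o(1))$. The errors are uniform in $N$. For small $\epsilon$ and large $n$, this contradicts (b). ∎

**Claim 3.9.** *Every non-flat leaf $L$ is properly embedded in $\mathbb R^3$.*

*Proof.* Suppose not. Since $L$ is not a limit leaf, its closure meets one of the planes of Claim 3.7. We may assume this plane is $\Pi=\{x_3=0\}$ and that $d=-x_3$ is positive on $L$.

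Choose $h>0$ small with $h<\sup_Ld$, and put $W=\{0<d\le h\}$. The leaf $L$ meets every horizontal plane in $W$. Hence $W$ contains no point of $S$ and meets no limit leaf, and $L\cap W$ is properly embedded in $W$. We will find a parabolic surface on which $d$ violates the minimum principle.

*Step 1: $L$ is nearly horizontal away from $S\cap\Pi$.* Let $p\in W$, and suppose $r_\infty(p)$ and $h$ are less than a sufficiently small constant depending on $K$ and $K_1$. Lemma 3.2 gives small cores near $p$. The limits of their wings cannot cross $\Pi$, so their directions are within $O(\tau)$ of vertical. Their chains therefore cross $\Pi$ within $c/10$ of $p$.

The sizes at the crossing tend to zero, since a limit layer cannot cross $\Pi$. So $S\cap\Pi$ has a point within $c/10$ of $p$.

Thus $r_\infty$ has a positive lower bound on the part of $W$ at distance at least $c/2$ from $S\cap\Pi$. After decreasing $h$, we have $|\nu\times e_3|\le\tau$ on this part of $L$, because $L$ does not meet $\Pi$.

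Suppose for now that $S\cap\Pi=\{0\}$. Apply Lemma 3.4 to cores shrinking to $0$, and pass to limits of the functions $a$ and $s$. Then $s(0)=0$ and $s>0$ on $[-h,0)$. On $L\cap(W-T)$ we have $|\nu\times e_3|=O(\tau)$.

*Step 2: the exterior pieces are graphs.* On the universal cover of $W-T$, use the coordinates $\xi=t-Ks(x_3)\ge0$, the polar angle $\theta$ about $a(x_3)$, and $x_3$. Let $G$ be a component of the preimage of $L$.

The surface $G$ is connected and properly embedded in a simply-connected space, so it separates. Consecutive crossings of $G$ by a coordinate line $(\xi,\theta)=\text{constant}$ therefore have opposite signs. But these lines are nearly vertical, and $\nu_3$ has one sign on $G$. Hence $G$ meets each line at most once.

*Step 3: construction of the surface.* Put $h_0=h/20$. Suppose some point of $L\cap\partial T$ has $d<h_0$. Follow its limit layer along the chain, from depth $3h_0$ towards $\Pi$. This gives a strip in $\overline T$ whose two edges are spirals on $\partial T$.

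Since $s(z)\le2|z|/K^2$, the chain has infinitely many steps. So along both edges $d\to0$ and, after a reflection, $\theta\to+\infty$. Attach to the strip the components $G_1,G_2$ of Step 2 that contain lifts of its edges. Call the resulting abstract surface $U$.

Any point of $G_i$ over $\partial T$ with $d<h_0$ begins a spiral in $G_i$ along which $\theta\to+\infty$. By Step 2, this spiral is part of the attached edge. Therefore $d\ge h_0$ on $\partial U$.

If no point of $L\cap\partial T$ has $d<h_0$, let $U$ be a component $G$ containing a point with $d<h_0$. Again $d\ge h_0$ on $\partial U$.

*Step 4: parabolicity.* Put $\lambda=t+s(x_3)$, and multiply the induced metric on $U$ by $\lambda^{-2}$. A path of finite length in the new metric has finite Euclidean length and stays away from $S$. So the new metric is complete as a metric with boundary.

On a helicoid, the polar angles at the two ends of a ruling differ by $\pi$. After adding a constant on $G_2$, we can thus extend $\theta$ across the strip so that it changes by about $1$ from each core to the next. The functions $\theta$ and $\log\lambda$ are then Lipschitz in the new metric.

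A ball of large radius $R$ consequently lies in $\{|\theta|+|\log\lambda|\le R'\}$, with $R'$ a fixed multiple of $R$. The part of the strip in this set meets at most a multiple of $R'$ cores, each contributing bounded area. By Step 2, each exterior piece contributes area at most
$$C\int_{-R'}^{R'}\int_0^{e^{R'}}\frac{d\xi\,d\theta}{\max(\xi,e^{-R'})}\le C(R')^2 .$$
So $U$ has quadratic area growth in the new metric.

If $S\cap\Pi=\emptyset$, apply the separation argument of Step 2 to $W$ itself. Each component of $L\cap W$ is then a graph with bounded gradient. Let $U$ be one containing a point with $d<h_0$, with its induced metric. It is also complete, with quadratic area growth and $d\ge h_0$ on $\partial U$.

In every case, $v=(h_0-d)^+$ is bounded, subharmonic and non-constant on $U$, and it vanishes on $\partial U$. Logarithmic cutoff functions $\phi$ give
$$\int_U\phi^2|\nabla v|^2\le4h_0^2\int_U|\nabla\phi|^2\longrightarrow0,$$
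a contradiction. ∎

We now finish the proof of the proposition. If there is a non-flat leaf, Claim 3.9 and (F2) show that it is the only leaf. Then $S=\emptyset$ by Claim 3.6, and Lemma 2.4 gives item 2. If all leaves are flat and $S=\emptyset$, we have item 1.

Suppose all leaves are flat and $y\in S$. Advance cores shrinking to $y$ in both directions. Their sizes tend to zero uniformly on compact sets; otherwise, since sizes change slowly, there would be a limit layer.

By Claims 3.6–3.8, the wings of all these cores converge to horizontal planes. Lemma 3.3(3) shows that their directions are within $C/K+o(1)$ of vertical, uniformly on compact sets. The chains therefore converge to a $(C/K)$-Lipschitz graph over the whole $x_3$-axis, contained in $S$. By Claim 3.8 this graph is all of $S$, and the planes through its points fill $\mathbb R^3$. ∎

The assumption of control can now be removed.

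**Proposition 3.10.** *There is $\delta_0=\delta_0(k,K)>0$ such that every $(k,\delta_0)$-admissible surface in $\mathbb B(1/\delta_0)$ is controlled in $\mathbb B(1)$.*

*Proof.* Say that a core *fails at scale $R$* if it has size $R$ and does not advance, or if $R\ge Ks$ and it does not spread to scale $R$. If the proposition is false, there is an admissible sequence with failures at scale at most $1$ centered in $\mathbb B(1)$.

For fixed $n$, the scales of failures centered in $\mathbb B(R_n/2)$ have a positive lower bound, because $r_{M_n}$ does. Choose a failure, with center $x$ and scale $R$, for which $R/(R_n/2-|x|)$ is at most twice its infimum. These ratios tend to zero. Every failure centered within $(R_n/2-|x|)/2$ of $x$ has scale at least $R/4$.

Translate $x$ to $0$ and dilate so that $R=5$. The new sequence is admissible and is eventually controlled in each compact set, so Proposition 3.5 applies. Let $s_n\le5$ be the size of the failing core, and pass to a subsequence along which $s_n$ and the direction converge.

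Suppose $s_n\to s>0$. Then there is a limit layer, so the limit is a helicoid. By the choice of $\eta$, its axis and pitch are close enough to those of the core that the core advances for large $n$, by Lemma 2.4. If $Ks_n\le5$, then at distance at least $5\tau$ from the axis of the core, the normals in $\mathbb B(5)$ make an angle at most $C/(\tau K)<\tau$ with that axis. So the core also spreads to scale $5$.

Suppose $s_n\to0$. Then the failure is one of spreading, and $0\in S$. After a rotation, the leaves are horizontal and $S\cap\mathbb B(6)$ lies within $C/K<\tau$ of the $x_3$-axis. The core again spreads to scale $5$ for large $n$.

Both cases contradict the failure. ∎

*Proof of Theorem 2.3.* By Proposition 3.10, Proposition 3.5 applies to every admissible sequence, for every large $K$. Since $S$ and $\mathcal L$ do not depend on $K$, the curve in its last alternative is a vertical line. ∎

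## 4. The proofs of Theorems 1.1 and 1.2.

From now on $K$ is fixed, and constants may depend on $k$ and $X$.

**Corollary 4.1.** *There is $\varepsilon_1=\varepsilon_1(k)>0$ with the following property. If $M$ is $(k,\varepsilon_1)$-admissible in $\mathbb B(1/\varepsilon_1)$ and misses a ball of radius $1$ contained in $\mathbb B(3)$, then $r_M\ge\varepsilon_1$ on $\mathbb B(3)$.*

*Proof.* A sequence of counterexamples has $S\ne\emptyset$. By Theorem 2.3, every point of $\mathbb R^3$ is then a limit of points of the surfaces. This contradicts the existence of the empty balls. ∎

Under hypothesis (1), the surface $M^+=M\cap\mathbb B(R)\cap\{x_3>0\}$ is properly embedded in $\mathbb B(R)$ and misses the lower half-ball. If it is $(k,\varepsilon_1)$-admissible in $\mathbb B(\delta R)$, then Corollary 4.1 gives
$$r_{M^+}\ge\varepsilon_1^2\delta R\quad\text{on }\mathbb B(3\varepsilon_1\delta R).\tag{4}$$
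It remains to check admissibility for a fixed small $\delta$.

*Proof of Theorem 1.2.* The genus is zero, and (a) holds in $\mathbb B(\delta R)$ with constant $C\delta$. For (b) it suffices, by general position, to consider a simple closed curve $\gamma\subset M^+\cap\mathbb B(\delta R)$. It bounds a disk $\Delta\subset M$.

For small $c_*$, each coordinate sphere $\partial\mathbb B(\rho)$ with $\rho\le R$ has mean curvature greater than $\frac1{2R}$. Considering the maximum of $|x|$ on $\Delta$, we get $\Delta\subset\mathbb B(\delta R)$. The first variation formula for the position vector field gives
$$(2-C\delta)\,\mathrm{Area}(\Delta)\le C\delta R\,\mathrm{Length}(\gamma).$$
The same formula for a coordinate field gives
$$\Big|\int_\gamma\langle n,\partial_i\rangle\Big|\le\frac CR\,\mathrm{Area}(\Delta)\le C\delta\,\mathrm{Length}(\gamma).$$
Up to sign and an error $C\delta\,\mathrm{Length}(\gamma)$, this integral is the $i$-th component of $\int_\gamma\nu\times dx$. So (b) holds with constant $C\delta$, and (4) proves the theorem. ∎

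Now let $M\subset X$ have zero flux, and let $R_X$ be small unless $X=\mathbb R^3$. In normal coordinates there are right-invariant fields $Y_i=\partial_i+O(|x|)$. A closed curve $\gamma\subset M\cap\mathbb B(\rho)$ bounds a cone of area at most $C\rho\,\mathrm{Length}(\gamma)$. Definition 2.1 therefore gives
$$\Big|\int_\gamma\nu\times dx\Big|\le C(1+H)\rho\,\mathrm{Length}(\gamma),\tag{5}$$
where $1+H$ may be replaced by $H$ in $\mathbb R^3$. The same bound controls the quantities in (a). So we need an upper bound for $HR$.

Decrease $\delta_0$ so that Lemmas 2.5, 3.2 and 3.3 apply under the hypotheses of the next lemma.

**Lemma 4.2.** *Given $H_0>0$ there is $r_0>0$ with the following property. Let $M$ be $(k,\delta_0)$-admissible in $\mathbb B(1/\delta_0)$, for a metric with $|\partial^2g|\le\delta_0$. If each component has constant mean curvature at least $H_0$, then $r_M(0)\ge r_0$.*

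*Proof.* Otherwise Lemma 3.2 and Proposition 3.10 give a sequence of cores shrinking to $0$, with wings $u_n$. Inequality (2) holds with no error term, so the separation of $u_n$ tends to zero on $c/2\le\rho\le c$.

The other half of the same layer gives a wing that lies between two consecutive sheets of $u_n$ and has the opposite orientation. A subsequence of both wings converges in $C^1$ to the same graph, and the metrics converge in $C^1$. With respect to the upward normal, this graph weakly has mean curvature both at least $H_0$ and at most $-H_0$. This is impossible. ∎

**Proposition 4.3.** *Let $M$ be as in the first part of Theorem 1.1, without hypothesis (1). Let $p\in M$ and $R<R_X$. If the component through $p$ of the part of $M$ in the geodesic ball $B_X(p,R)$ misses $\partial M$, then $H\le C/R$.*

*Proof.* Suppose $H_nR_n\to\infty$. Use normal coordinates at $p_n$, and scale so that the mean curvature is $1$. Choose $\rho_n\to\infty$ so slowly that on $\mathbb B(\rho_n)$ the metrics converge smoothly and uniformly to $g_0$, and the normalized fields $Y_i$ to $\partial_i$. Let $M_n$ now denote the component in $\mathbb B(\rho_n)$ through the origin.

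By zero flux, as in (5), $M_n$ is admissible with an arbitrarily small constant in balls of a sufficiently small fixed radius. After a fixed dilation, Lemma 4.2 applies. With Schauder estimates, it bounds the curvature of $M_n$ uniformly on $\mathbb B(\rho_n-1)$.

The surface $M_n$ separates its ball, and its mean curvature vector points into one side. Two sheets cannot collapse together across that side. Their limits would touch with mean curvature vectors pointing towards each other, contrary to the comparison principle. So $M_n$ has a collar of fixed width on that side, and hence locally bounded area.

A subsequence converges to a complete limit. Let $\Sigma$ be its component through the origin. It has mean curvature $1$, bounded curvature and such a collar, and its compact domains are limits of diffeomorphic domains in $M_n$. Thus $\Sigma$ has genus at most $k$ and zero flux.

It is not compact, since the original surfaces are connected and have boundary. By (F6), an embedded Delaunay surface has zero flux. But its neck, of radius $a\le\frac12$, has flux of length $2\pi a(1-a)>0$. ∎

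*Proof of Theorem 1.1.* We may assume that $M^+$ contains a point $p\in\mathbb B(R/2)$. Proposition 4.3, applied at $p$ with radius $R/4$, gives $H\le C/R$. By (5), $M^+$ is $(k,C\delta)$-admissible in $\mathbb B(\delta R)$. Fix $\delta$ with $C\delta\le\varepsilon_1$. Then (4) and Schauder estimates give $|A_M|\le C/R$ on $M^+\cap\mathbb B(\varepsilon R)$. ∎

## 5. Consequences and an open question.

The preceding section also yields estimates that involve no plane. They extend the extrinsic radius and curvature estimates of [15].

**Corollary 5.1.** *Let $X$ and $k$ be as in Theorem 1.1, and let $M\subset X$ be a compact $H$-surface with non-empty boundary, genus at most $k$ and zero flux. Let $p\in M$ have ambient distance at least $R$ from $\partial M$, where $R<R_X$. Then $H\le C(X,k)/R$. If also $H\ge H_0>0$, then $|A_M|(p)$ is bounded in terms of $X$, $k$, $R$ and $H_0$.*

*Proof.* The first statement is Proposition 4.3. Given this bound, (5) shows that Lemma 4.2 applies after a dilation depending only on $X$, $k$ and $R$. Schauder estimates finish the proof. ∎

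One would like constants that do not depend on the genus, and we have not proved this. In Sections 2 and 3 the genus bound is used only in Lemma 2.4. Conversely, the intersections of a properly embedded minimal surface of zero flux with larger and larger balls satisfy (a) and (b) with $\delta=0$. Hence Theorem 2.3 without a genus bound is equivalent to the assertion that planes and helicoids are the only connected properly embedded minimal surfaces in $\mathbb R^3$ with zero flux. To our knowledge, this assertion is open for surfaces with one end and infinite genus.

## References

1. J. Bernstein and C. Breiner, *Conformal structure of minimal surfaces with finite topology*, Comment. Math. Helv. 86 (2011).
2. H. I. Choi, W. H. Meeks III and B. White, *A rigidity theorem for properly embedded minimal surfaces in $\mathbb R^3$*, J. Differential Geom. 32 (1990).
3. T. H. Colding and W. P. Minicozzi II, *The space of embedded minimal surfaces of fixed genus in a 3-manifold I*, Ann. of Math. 160 (2004).
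4. T. H. Colding and W. P. Minicozzi II, *The space of embedded minimal surfaces of fixed genus in a 3-manifold IV*, Ann. of Math. 160 (2004).
5. T. H. Colding and W. P. Minicozzi II, *Multi-valued minimal graphs and properness of disks*, Int. Math. Res. Not. (2002).
6. D. Fischer-Colbrie and R. Schoen, *The structure of complete stable minimal surfaces in 3-manifolds of nonnegative scalar curvature*, Comm. Pure Appl. Math. 33 (1980).
7. D. Hoffman and W. H. Meeks III, *The strong halfspace theorem for minimal surfaces*, Invent. Math. 101 (1990).
8. R. Jiang, *Area bounds for constant mean curvature surfaces in hyperbolic 3-manifolds*, arXiv:2509.09881.
9. W. H. Meeks III, *The regularity of the singular set in the Colding and Minicozzi lamination theorem*, Duke Math. J. 123 (2004).
10. W. H. Meeks III and J. Pérez, *Constant mean curvature surfaces in metric Lie groups*, Contemp. Math. 570 (2012).
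11. W. H. Meeks III, J. Pérez and A. Ros, *Limit leaves of an $H$ lamination are stable*, J. Differential Geom. 84 (2010).
12. W. H. Meeks III, J. Pérez and G. Tinaglia, *Constant mean curvature surfaces*, arXiv:1605.02512.
13. W. H. Meeks III and H. Rosenberg, *The uniqueness of the helicoid*, Ann. of Math. 161 (2005).
14. W. H. Meeks III and G. Tinaglia, *The Dynamics Theorem for CMC surfaces in $\mathbb R^3$*, J. Differential Geom. 85 (2010).
15. W. H. Meeks III and G. Tinaglia, *Curvature estimates for constant mean curvature surfaces*, arXiv:1502.06110.
16. W. H. Meeks III and G. Tinaglia, *One-sided curvature estimates for H-disks*, arXiv:1408.5233.
17. W. H. Meeks III and G. Tinaglia, *Limit lamination theorems for H-surfaces*, arXiv:1510.07549.
18. R. Pedrosa, *The isoperimetric problem in spherical cylinders*, Ann. Global Anal. Geom. 26 (2004).
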